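# The Frankel problem for orthogonal bisectional curvature on Hermitian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact Hermitian manifold of dimension $n\ge2$ with quasi-positive orthogonal bisectional curvature is biholomorphic to $\mathbb P^n$. No Kähler hypothesis is made on the metric or on the manifold. A Fano manifold carries a Hermitian metric of nonnegative orthogonal bisectional curvature if and only if it is rational homogeneous. The proofs use Ustinovskiy's Hermitian curvature flow and torsion-twisted connection.

## 1. Introduction

Let $(X,g)$ be a compact connected Hermitian manifold of dimension $n$, with Chern curvature $\Omega$. Its *orthogonal bisectional curvature* is $\Omega(\xi,\bar\xi,\eta,\bar\eta)$, evaluated on nonzero orthogonal $(1,0)$-vectors $\xi,\eta$. We write $\mathrm{OB}\ge0$ or $\mathrm{OB}>0$ for its sign. *Quasi-positive* means nonnegative everywhere and positive in all directions at some point.

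**Previous results.** If $g$ is Kähler, $n\ge2$ and $\mathrm{OB}>0$, then $X\cong\mathbb P^n$. This is due to Chen [Ch] and Gu–Zhang [GZ], with other proofs by Wilking [Wi] and Feng–Liu–Wan [FLW]. Extending Mok [Mo], Gu–Zhang also treated Kähler metrics with $\mathrm{OB}\ge0$. The Fano manifolds that occur there are Hermitian symmetric.

For Hermitian metrics, Ustinovskiy [U1] characterized $\mathbb P^n$ by quasi-positivity of the *full* bisectional (Griffiths) curvature, and he studied the semipositive case in [U3]. He also proved that his flow preserves $\mathrm{OB}>0$ [U2]. Kalafat–Koca [KK] treated the Levi-Civita version of $\mathrm{OB}>0$ on conformally Kähler surfaces.

To my knowledge, the Hermitian version of the Chen–Gu–Zhang theorem has remained open. Griffiths positivity makes the Chern–Ricci form a Kähler form, whereas $\mathrm{OB}>0$ supplies no evident closed positive form. Related conditions do not force $X$ to be Kähler: a Hopf surface can have positive real bisectional curvature [LR].

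**Theorem A.** *A compact connected Hermitian manifold of dimension $n\ge2$ with quasi-positive orthogonal bisectional curvature is biholomorphic to $\mathbb P^n$.*

**Theorem B.** *A Fano manifold admits a Hermitian metric with $\mathrm{OB}\ge0$ if and only if it is a rational homogeneous space $G/P$.*

**Corollary C.** *A compact connected Hermitian manifold with $\mathrm{OB}\ge0$ and quasi-positive first Chern–Ricci form is rational homogeneous.*

The condition $\mathrm{OB}\ge0$ is strictly weaker than Griffiths semipositivity. For example, it holds for a product metric on $\mathbb P^1\times C$ with $C$ of genus two. As a special case, Theorem B proves the conjecture of [U1, §6] that Fano manifolds with a Griffiths semipositive metric are homogeneous.

I do not claim the Campana–Peternell conjecture for nef tangent bundles. It is known through dimension five (see [Ka]) and announced in dimension six [OA]. Nef vector bundles need not carry Griffiths semipositive metrics [DX].

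**Method.** The key idea of [U1] is that a torsion-twisted connection absorbs the first-order terms that obstruct the tensor maximum principle. For Theorem A we use it twice. First, we show that the flow collapses the metric in $L^1$ in finite time. Second, a linear heat equation turns this collapse into a Kähler form in $c_1(X)$.

For Theorem B, the flow makes the metric real-analytic. Polarizing the inverse metric gives local holomorphic vector fields that obey a conservation law along rational curves. We globalize these fields using Hwang and Mok's idea of analytic continuation along rational curves [HM].

## 2. The flow

Write $TX$ for the holomorphic tangent bundle and $\nabla,T$ for the Chern connection and its torsion. Let $h=(h^{i\bar j})$ be the inverse metric, and put $\Delta=h^{i\bar j}\partial_i\partial_{\bar j}$. We identify real $(1,1)$-forms with Hermitian forms and write $\alpha(\xi)=\alpha_{k\bar l}\xi^k\bar\xi^l$. Thus $\partial\bar\partial\varphi$ denotes the complex Hessian.

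For a covector $p=g(\cdot,\bar\eta)$, put $R(\xi,p)=\Omega(\xi,\bar\xi,\eta,\bar\eta)$. In coordinates,
$$R(\xi,p)=\big(\partial_k\partial_{\bar l}h^{i\bar j}-g_{a\bar b}\,\partial_kh^{i\bar b}\,\partial_{\bar l}h^{a\bar j}\big)\xi^k\bar\xi^lp_i\bar p_j .$$
So $\mathrm{OB}\ge0$ means that $R(\xi,p)\ge0$ whenever $p(\xi)=0$. Along a holomorphic curve $\zeta\mapsto(f(\zeta),p(\zeta))$ in $T^*X$,
$$\partial_\zeta\partial_{\bar\zeta}|p|^2=|\nabla_\zeta p|^2+R(\dot f,p).\tag{1}$$
Consequently $\partial_\zeta\partial_{\bar\zeta}\log|p|^2\ge R(\dot f,p)/|p|^2$, with equality where $\nabla_\zeta p=0$. The first Chern–Ricci form $\rho=\partial\bar\partial\log\det h$ satisfies $\rho(\xi)=\sum_aR(\xi,p_a)$ for any unitary coframe $(p_a)$.

In a unitary frame $(e_a)$, the flow of [U1] is
$$\partial_t|p|^2=S(p)+Q(p),\qquad S(p)=\sum_aR(e_a,p),\quad Q(p)=\tfrac12\sum_{a,b}|p(T(e_a,e_b))|^2.\tag{2}$$
Substituting $\Gamma_{ka}^i=-g_{a\bar b}\partial_kh^{i\bar b}$ gives
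$$\partial_th^{i\bar j}=h^{k\bar l}\partial_k\partial_{\bar l}h^{i\bar j}-\partial_kh^{i\bar l}\,\partial_{\bar l}h^{k\bar j}.\tag{3}$$
There is a unique solution $g_t$ on a maximal interval $[0,\tau)$ [ST]. Smooth solutions of analytic parabolic systems are analytic in space [Fr], so $g_t$ is real-analytic for $t>0$.

Let $D_\xi\eta=\nabla_\xi\eta-T(\xi,\eta)$ be the torsion-twisted connection. Regard $R$ as a Hermitian form on $\operatorname{End}TX$, with $R(\xi\otimes p)=R(\xi,p)$. Write $R(a)=\sum_i\kappa_i|\operatorname{tr}(v_ia)|^2$ in a unitary basis $(v_i)$, and set
$$R^2(a)=\sum_i\kappa_i^2|\operatorname{tr}(v_ia)|^2,\qquad R^\#(a)=\sum_{i<j}\kappa_i\kappa_j|\operatorname{tr}([v_i,v_j]a)|^2 .$$
Ustinovskiy's evolution equation ([U1], in the form given in [U2, §1]) is
$$\partial_tR=\Delta^DR+R^2+R^\#+P+\operatorname{ad}_\nu R.\tag{4}$$
Here $\Delta^D$ is the Laplacian of $D$, the form $P$ is semipositive, and $\nu$ is an endomorphism field.

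The next lemma follows the method of [Wi, U2]. The exact constant in (b) will matter.

**Lemma 1.**

(a) *The flow preserves $\mathrm{OB}\ge0$. If $\mathrm{OB}$ is initially quasi-positive, it is positive for $t>0$.*

(b) *If $R_0(\xi,p)\ge-|p(\xi)|^2$ for all $\xi,p$, then*
$$R_t(\xi,p)\ge-\frac{|p(\xi)|^2}{1+t}.\tag{5}$$

*Proof.* Work on $[0,t_1]$ with $t_1<\tau$. Put $I(a)=|\operatorname{tr}a|^2$ and $E(a)=|a|^2_{g_0}$.

In case (a), let $\Sigma=\{\xi\otimes p:p(\xi)=0\}$ and $c=0$. Let $\beta$ solve $\partial_t\beta=\Delta\beta$, with smooth initial value $0\le\beta_0\le1$ such that $R_0\ge\beta_0^2E$ on $\Sigma$. In the quasi-positive case take $\beta_0\not\equiv0$, so that $\beta>0$ for $t>0$. In case (b), let $\Sigma$ consist of all $\xi\otimes p$, and put $c=1/(1+t)$ and $\beta=0$.

For large $L$ and $0<\eta\le e^{-Lt_1}$, set
$$b=\eta e^{Lt}-e^{-Lt}\beta^2,\qquad U=R+cI+bE.$$
It suffices to show that $U>0$ on $\Sigma\setminus0$, with $L$ independent of $\eta$. This holds at $t=0$. Suppose it first fails at $a=\xi\otimes p$, where $E(a)=1$.

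The set $\Sigma$ is invariant under conjugation, hence under $D$-parallel transport. Therefore $\Delta^DU(a)\ge0$ and $\operatorname{ad}_\nu U(a)=0$.

Adding the second variations of $U$ along conjugation by $e^{sy}$ and by $e^{isy}$ gives $U([y,a])\ge0$ for every endomorphism $y$. The skew form $\operatorname{tr}([\cdot,\cdot]a)$ descends to $\operatorname{End}/\ker\operatorname{ad}_a$, which is dual to $\operatorname{im}\operatorname{ad}_a$. So $U^\#(a)$ depends only on the restriction of $U$ to $\operatorname{im}\operatorname{ad}_a$. That restriction is semipositive, and hence $U^\#(a)\ge0$.

In case (b), the first variation in $\xi$ gives $U(a,\xi'\otimes p)=0$ for all $\xi'$. Choose $\xi'$ with $|\xi'||p|=|p(\xi')|=1$. Then
$$R^2(a)\ge|R(a,\xi'\otimes p)|^2\ge c^2I(a)-C|b|.$$
The resulting lower bound for $R^2(a)$ is trivial in case (a).

The form $I$ is $D$-parallel and conjugation-invariant, and adding a multiple of $I$ does not change $R^\#$. Since $c'+c^2=0$, equation (4) gives
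$$\partial_tU(a)\ge(\partial_t-\Delta)b-C(|b|+|\partial b|),$$
with $C$ independent of $L$ and $\eta$. But
$$(\partial_t-\Delta)b=L\eta e^{Lt}+e^{-Lt}(L\beta^2+2|\partial\beta|^2).$$
For $L>C+C^2$ we obtain $\partial_tU(a)>0$, a contradiction. ∎

## 3. Collapse of the flow

Assume the hypotheses of Theorem A. By Lemma 1(a), we may assume that $g_0$ has $\mathrm{OB}>0$. By compactness, $R_0(\xi,p)\ge-c|p(\xi)|^2$ for some constant $c$. After rescaling $g_0$ we may take $c=1$, so (5) holds. Fix $\delta>0$ such that
$$R_0(\xi,p)\ge3\delta|\xi|_0^2|p|_0^2\quad\text{when }p(\xi)=0 .$$

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $g_0$ relative to $g_t$, and let $w_r$ be their $r$-th elementary symmetric function. Put
$$u=1/\lambda_n,\qquad w=w_1,\qquad M(t)=\max_Xw.$$
Thus $u=\max_p|p|_0^2/|p|_t^2=\max_\xi|\xi|_t^2/|\xi|_0^2$. Integrals over $X$ use the volume form of $g_0$, normalized to have mass one.

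**Lemma 2.** *Fix $t$ and a smooth real function $\Psi$ on $X$. Suppose $(x,[p])$ maximizes $\Psi+\log(|p|_0^2/|p|_t^2)$. Then*
$$R_t(\xi,p)/|p|_t^2\ge3\delta|\xi|_0^2+\partial\bar\partial\Psi(\xi)\qquad\text{for }\xi\in\ker p.\tag{6}$$
*If $\partial\bar\partial\Psi\ge-\delta g_0$, then also $\partial_t\log|p|_t^2\ge\delta w(x)-1/(1+t)$.*

*Proof.* Extend $p$ holomorphically with $\nabla^{g_t}p=0$ at $x$. The second derivative test and the logarithmic form of (1) give (6).

Choose a $g_t$-unitary eigenbasis with $|e_i|_0^2=\lambda_i$ and $\ker p=\langle e_1,\dots,e_{n-1}\rangle$. Apply (6) to $e_1,\dots,e_{n-1}$ and (5) to $e_n$. By (2),
$$\partial_t\log|p|_t^2\ge2\delta\sum_{i<n}\lambda_i-\frac1{1+t}.$$
Since $n\ge2$, we have $\sum_{i<n}\lambda_i\ge w/2$. ∎

Take $\Psi=0$. The locally Lipschitz function $\bar u(t)=\max_Xu$ then satisfies $\bar u'\le-\delta+\bar u/(1+t)$ almost everywhere. Hence $0<\bar u/(1+t)\le1-\delta\log(1+t)$, and so
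$$\tau<\infty,\qquad g_t\le(1+\tau)g_0.\tag{7}$$

The function $w_r$ is the squared norm of the identity section of $\Lambda^rT^*X\otimes\Lambda^rTX$, with $g_t$ used on the first factor and $g_0$ on the second. By (5) and (7), $R_t(\xi,p)\ge-C|\xi|_0^2|p|_t^2$. The logarithmic form of (1) for this bundle therefore gives a constant $A\ge1$, independent of $t$, such that
$$\partial\bar\partial\log w_r\ge-Ag_0.$$
The functions $\varphi$ with $\partial\bar\partial\varphi\ge-Ag_0$ and $\max\varphi=0$ form a relatively compact subset of $L^1$, by the standard compactness theorem for plurisubharmonic functions. In particular, for a constant $B$,
$$\int_X\log w_r\ge\max_X\log w_r-B.\tag{8}$$

**Lemma 3.** $\int_0^\tau M\,dt=\infty$.

*Proof.* Suppose the integral is finite.

*Step 1: $M$ is bounded.* Let $p=dz^i$ in a chart. Since $p$ is closed, $p\circ T$ is, up to sign, the antisymmetrization of $\nabla p$. So $Q(p)\le2|\nabla p|^2$. By (1) and (5), the form $\gamma=\partial\bar\partial|p|_t^2+p\otimes\bar p$ is semipositive, and
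$$\partial_t|p|_t^2\le2\Delta|p|_t^2-S(p)\le2\operatorname{tr}_{g_t}\gamma\le2M\operatorname{tr}_{g_0}\gamma .$$

Take a finite partition of unity $(\chi_\alpha)$ subordinate to charts, and put $J=\sum_{\alpha,i}\int\chi_\alpha|dz_\alpha^i|_t^2$. By (7), $M$ has a positive lower bound. Two integrations by parts therefore give $J'\le CM^2$. By (8) and Jensen's inequality, $M\le e^B\int w\le CJ$. Thus $J'\le CMJ$, so $J$ and $M$ are bounded. The metrics $g_t$ are then uniformly equivalent to $g_0$.

*Step 2: $|\nabla^{g_0}h|_{g_0}$ is bounded.* Otherwise, choose $(x_j,t_j)$ at which this quantity equals its maximum $\Lambda_j\to\infty$ over $X\times[0,t_j]$. We may assume that $x_j$ converges inside one chart. Put
$$h_j(z,s)=h(x_j+z/\Lambda_j,\ t_j+s/\Lambda_j^2).$$
These matrices solve (3) on domains exhausting $\mathbb C^n\times(-\infty,0]$. They are uniformly bounded and uniformly positive, their spatial gradients are bounded, and $|\partial h_j(0,0)|\ge1/C$.

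Each entry solves a uniformly parabolic scalar equation with bounded right side. The interior Krylov–Safonov, $W^{2,1}_q$ and Schauder estimates, applied in that order, bound all derivatives locally. So a subsequence of $h_j(\cdot,0)$ converges smoothly on compact sets to a bounded $h_\infty$.

For a constant covector $p$, (1) and (5) give $\partial\bar\partial|p|^2_{h_j}\ge-\Lambda_j^{-2}p\otimes\bar p$. Hence $|p|^2_{h_\infty}$ is a bounded plurisubharmonic function on $\mathbb C^n$, and so it is constant. This contradicts $\partial h_\infty(0)\ne0$.

The same interior estimates now bound all derivatives of $h$ on $[\tau/2,\tau)$. The flow therefore extends past $\tau$, a contradiction. ∎

For each integer $N\ge2$, choose $t_N<\tau$ with $\int_0^{t_N}M\,dt=N$. A subscript $N$ will mean evaluation at $t_N$. Put $\varepsilon=\delta/A$.

**Lemma 4.** *There are smooth functions $\Psi_N\le0$ such that*
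$$\partial\bar\partial\Psi_N\ge-\delta g_0,\qquad\int_X\Psi_N\ge-\varepsilon B,\qquad u_N\le e^\tau N^{-\varepsilon}e^{-\Psi_N}.$$
*In particular, $g_N\to0$ in $L^1$.*

*Proof.* For $t\le t_N$, set
$$\psi_t=\log\frac{w}{M(t)},\qquad\Psi(t)=\frac\varepsilon N\int_0^tM(s)\psi_s\,ds,$$
and let $\Psi_N=\Psi(t_N)$. Then $\Psi(t)\le0$ and $\partial\bar\partial\Psi(t)\ge-\delta g_0$. By (8), $\int_X\Psi(t)\ge-\varepsilon B$.

Let $F=\Psi(t)+\log(|p|_0^2/|p|_t^2)$. At a maximum of $F(\cdot,t)$, Lemma 2 gives
$$\partial_tF\le1+M\Big(\frac\varepsilon N\psi_t-\delta e^{\psi_t}\Big)\le1-\frac{\varepsilon\log N}{N}M .$$
The last step uses $ay-\delta e^y\le a\log(a/\delta)$ for $a>0$, together with $\varepsilon\le\delta$. Since $F=0$ initially, integration yields $\Psi_N+\log u_N\le\tau-\varepsilon\log N$.

The $\Psi_N$ are bounded in $L^1$, so $u_N\to0$ in measure. By (7), the convergence also holds in $L^1$. ∎

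**Lemma 5.** *There is no smooth real function $f_0$ with $\rho_0=\partial\bar\partial f_0$.*

*Proof.* Suppose there is. Then $\rho_N=\partial\bar\partial f_N$, where $f_N=f_0+\log w_n(t_N)$. Work at time $t_N$, and let $(x,[p])$ be a maximum point in Lemma 2 for $\Psi=f_N+\Psi_N$.

The point $x$ maximizes $f_N+\log u+\Psi_N$. Since $uw_n\le w_{n-1}\le nuw_n$, this function differs from $\log w_{n-1}+\Psi_N$ by a uniformly bounded amount. Comparing its maximum with its mean gives
$$\max_X\log w_{n-1}+\Psi_N(x)\ge\int_X(\log w_{n-1}+\Psi_N)-C .$$
By (8), $\Psi_N(x)\ge-C'$. Lemma 4 then gives $u_N(x)\le C''N^{-\varepsilon}$.

On the other hand, take $0\ne\xi\in\ker p$. By (6) and then (5),
$$\frac{R_N(\xi,p)}{|p|_N^2}\ge2\delta|\xi|_0^2+\rho_N(\xi)\ge2\delta|\xi|_0^2+\frac{R_N(\xi,p)}{|p|_N^2}-|\xi|_N^2 .$$
Hence $u_N(x)\ge2\delta$, which is impossible for large $N$. ∎

## 4. A twisted heat equation and the proof of Theorem A

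For a fixed Hermitian metric, define an operator on real $(1,1)$-forms by
$$(\mathcal L\alpha)_{k\bar l}=h^{i\bar j}\partial_i\partial_{\bar j}\alpha_{k\bar l}+\partial_kh^{i\bar j}\,\partial_{\bar j}\alpha_{i\bar l}+\partial_{\bar l}h^{i\bar j}\,\partial_i\alpha_{k\bar j}+\partial_k\partial_{\bar l}h^{i\bar j}\,\alpha_{i\bar j}.$$
This does not depend on the coordinates. Indeed, it is linear in the 2-jet of $h$. For $h=v\otimes\bar v'$ with $v,v'$ holomorphic, it is the composition of the Lie derivatives along $v$ and $\bar v'$. Such tensors span all 2-jets.

Let $\mathcal P_s$ be the solution operator of the linear parabolic system $\partial_s\alpha=\mathcal L\alpha$. If $d\alpha=0$, then $\mathcal L\alpha=\partial\bar\partial\operatorname{tr}\alpha$. By uniqueness,
$$\mathcal P_s(\rho+\partial\bar\partial\varphi)=\rho+\partial\bar\partial\varphi(s),\quad\text{where }\ \partial_s\varphi(s)=\Delta\varphi(s)+\operatorname{tr}\rho,\quad\varphi(0)=\varphi.\tag{9}$$

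The next lemma is a Hermitian analogue of a familiar property of the Kähler heat equation (compare [NT]).

**Lemma 6.** *Assume $\mathrm{OB}\ge0$. If $\alpha\ge0$, then $\mathcal P_s\alpha\ge0$. If $\alpha$ is quasi-positive, then $\mathcal P_s\alpha>0$ for $s>0$.*

*Proof.* Suppose a form $\gamma\ge0$ has a null vector $\xi$ at $x$. Write $\gamma_x=\sum_ap_a\otimes\bar p_a$, so that $p_a(\xi)=0$ for all $a$. Extend $\xi$ holomorphically with $D\xi=0$ at $x$. In coordinates, this condition is $h^{i\bar j}\partial_i\xi^k=\xi^m\partial_mh^{k\bar j}$. Expanding $\Delta(\gamma(\xi))$ and using the coordinate formula for $R$, we obtain at $x$
$$(\mathcal L\gamma)(\xi)=\Delta\big(\gamma(\xi)\big)+\sum_aR(\xi,p_a)\ge\sum_aR(\xi,p_a)\ge0.\tag{10}$$

Now take $b=\eta e^{Ls}-e^{-Ls}\beta^2$ as in Lemma 1, with $\alpha\ge\beta_0^2g$, and put $\gamma=\mathcal P_s\alpha+bg$. At a first null vector $\xi$ of unit length, (10) gives
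$$\partial_s\gamma(\xi)\ge(\partial_s-\Delta)b-C(|b|+|\partial b|)>0$$
for large $L$. This is a contradiction. Letting $\eta\to0$ proves both statements. ∎

**Lemma 7.** *Assume $\mathrm{OB}\ge0$. Let $f:\mathbb P^1\to X$ be holomorphic and let $p\in H^0(f^*T^*X)$. Then $\nabla p=0$ and $R(\dot f,p)=0$. Consequently $f^*TX$ is globally generated. It is ample if $\mathrm{OB}>0$ and $f$ is nonconstant.*

*Proof.* The holomorphic 1-form $p(\dot f)\,d\zeta$ on $\mathbb P^1$ vanishes. By (1), $|p|^2$ is subharmonic, hence constant, and both terms on the right of (1) vanish. In particular a nonzero $p$ has no zeros, so $f^*TX$ has no negative summand. If $\mathrm{OB}>0$ and $f$ is nonconstant, then $p=0$, so there is no trivial summand either. ∎

**Proof of Theorem A.** Use the operator $\mathcal P_s$ of the metric $g_0$ from §3. Write $\rho_N=\rho_0+\partial\bar\partial\varphi_N$ with $\max\varphi_N=0$. A subsequence of $\varphi_N$ converges in $L^1$. By (9) and the smoothing property of the scalar heat equation, $\mathcal P_s\rho_N$ then converges smoothly for $s>0$ to a solution
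$$\alpha_s=\rho_0+\partial\bar\partial\varphi(s)$$
of $\partial_s\alpha=\mathcal L\alpha$.

By (5), $\rho_N\ge-g_N$. Lemma 6 gives $\mathcal P_s\rho_N\ge-\mathcal P_sg_N$. The right side tends to zero as a distribution, because $g_N\to0$ in $L^1$ and the adjoint of $\mathcal P_s$ preserves smooth test forms. Thus $\alpha_s\ge0$.

By Lemma 5, no $\alpha_s$ vanishes identically. The function $\operatorname{tr}\alpha_s\ge0$ solves the scalar heat equation, so it is positive everywhere.

Suppose $\alpha_s(\xi)=0$ for some $s>0$ and $\xi\neq0$. This is an interior minimum in $s$, so $\partial_s\alpha_s(\xi)=0$. But some $p_a$ in (10) is nonzero, so $\mathrm{OB}>0$ gives $\partial_s\alpha_s(\xi)>0$. This contradiction shows that $\alpha_s>0$.

By Kodaira's theorem, $X$ is Fano. For a nonconstant $f:\mathbb P^1\to X$, the bundle $f^*TX$ is ample by Lemma 7, and it receives a nonzero map from $\mathcal O(2)$. Its degree is therefore at least $n+1$. Fact (F4) below gives $X\cong\mathbb P^n$. ∎

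## 5. Holomorphic vector fields from the metric

A rational curve $f$ is *free* if $f^*TX$ is globally generated, and *very free* if $f^*TX$ is ample. At a free curve, $\operatorname{Hom}(\mathbb P^1,X)$ is smooth with tangent space $H^0(f^*TX)$, and evaluation at any point of $\mathbb P^1$ is a submersion [Ko, II.3]. We also use the following facts.

- **(F1)** Fano manifolds are rationally connected. A rationally chain connected projective manifold is simply connected and has very free curves through every point [Ko, IV.3 and V.2]. The image of a Fano manifold under a smooth surjective morphism is Fano [KMM].
- **(F2)** A smooth projective family of rationally connected varieties over $\mathbb P^1$ has a section through any given point ([GHS] and [Ko, IV.6.10]).
- **(F3)** The cone of curves of a Fano manifold is polyhedral, and each face has a *contraction* with connected fibres onto a normal projective variety (the cone theorem). All fibres of a contraction are rationally chain connected [HMc].
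- **(F4)** A Fano $n$-fold on which every rational curve has anticanonical degree at least $n+1$ is $\mathbb P^n$ [CMS].

Let $X$ be a projective manifold on which all rational curves are free. Consider pairs $(f,p)$ with $f:\mathbb P^1\to X$ and $p\in H^0(f^*T^*X)$. Call such a pair *unobstructed* if $p$ extends to a holomorphic family of sections over a neighbourhood of $f$ in $\operatorname{Hom}(\mathbb P^1,X)$.

Let $\mathcal A_X$ be the sheaf of local holomorphic vector fields $v$ such that, for every unobstructed pair, the function $p(v\circ f)$ is locally constant where defined. Consider the following condition.

$(*)$ $X$ is Fano, all its rational curves are free, and $\mathcal A_X$ spans $TX$ at every point.

**Proposition 8.** *A Fano manifold with a Hermitian metric of $\mathrm{OB}\ge0$ satisfies $(*)$.*

*Proof.* Freeness follows from Lemma 7. By running the flow and using Lemma 1(a), we may assume that the metric is real-analytic. On a small coordinate ball $\mathbb B$ about any given point, write
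$$h^{i\bar j}(x)=K^{i\bar j}(x,x),$$
where $K(x,y)$ is holomorphic in $x$ and antiholomorphic in $y$ on $\mathbb B\times\mathbb B$.

Let $(f,p)$ be unobstructed, with $f(\zeta_0)\in\mathbb B$. Since evaluation is a submersion, $(f,p)$ belongs to a holomorphic family $(f_x,p_x)$ with $f_x(\zeta_0)=x$, for $x$ near $f(\zeta_0)$. The function
$$\Phi^j(x,y)=\partial_\zeta\big|_{\zeta_0}\Big(K^{i\bar j}(f_x(\zeta),y)\,p_{x,i}(\zeta)\Big)$$
is holomorphic in $x$ and antiholomorphic in $y\in\mathbb B$. On the diagonal, Lemma 7 gives
$$\Phi^j(x,x)=\partial_\zeta\langle p_x,dz^j\rangle=\langle\nabla_\zeta p_x,dz^j\rangle=0.$$
Hence $\Phi^j$ vanishes identically.

Thus, for every $y$ and $j$, the holomorphic vector field $K^{i\bar j}(\cdot,y)\partial_i$ belongs to $\mathcal A_X(\mathbb B)$. These fields span the tangent space at $y$, because $h(y)$ is invertible. ∎

It remains to prove the following statement, which involves no metric.

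**Theorem 9.** *If $X$ satisfies $(*)$, then $TX$ is globally generated.*

## 6. Proof of Theorem 9

We repeatedly use one observation. Choose $v_1,\dots,v_n\in\mathcal A_X$ spanning $T_xX$, and put $\Theta_s=e^{s_1v_1}\circ\dots\circ e^{s_nv_n}$. Then $s\mapsto\Theta_s(x)$ is a chart, and $d\Theta_s$ trivializes $TX$ over it. So any subset of $TX$ preserved by the local flows of $\mathcal A_X$ is holomorphically locally trivial over $X$. Since $X$ is connected, compositions of these flows act transitively.

### 6.1. Three lemmas

**Lemma 10.** *Let $X$ satisfy $(*)$, and let $\pi:X\to Y$ be a contraction. Then $Y$ is smooth and $\pi$ is a submersion. Germs of $\mathcal A_X$ project to germs of $\mathcal A_Y$, and $Y$ satisfies $(*)$.*

*Proof.* Let $Y^\circ\subset Y_{\rm reg}$ be a dense Zariski open set over which $\pi$ is smooth. The fibres over $Y^\circ$ are Fano. If $f$ lies in such a fibre and $q$ is a local holomorphic 1-form on $Y^\circ$, then $(f,\pi^*q)$ is unobstructed, because nearby curves are also contracted.

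Tangent vectors to very free curves of a fibre span its tangent spaces. So for $v\in\mathcal A_X$, the function $(\pi^*q)(v)$ is locally constant on these fibres. The flows of $\mathcal A_X$ therefore preserve the saturated subsheaf $V_\pi\subset TX$ that generically equals $\ker d\pi$. By transitivity, $V_\pi$ is a subbundle everywhere. It is integrable, and $\pi$ is constant on its leaves.

A contracted rational curve is free, so it is a limit of curves in fibres over $Y^\circ$. It is therefore tangent to $V_\pi$. By (F3), each fibre is, as a set, a single leaf. The leaves are thus compact and, by (F1), simply connected.

By Reeb stability, the leaf space is a complex manifold and the quotient map is a submersion. The leaf space maps holomorphically and bijectively to the normal variety $Y$, so it is isomorphic to $Y$.

By (F1), $Y$ is Fano. By (F2), a rational curve $\bar f$ in $Y$ lifts to a curve $f$ through any prescribed point above it. In particular $\bar f$ is free. If $(\bar f,q)$ is unobstructed, then so is $(f,\pi^*q)$. Hence projections of germs of $\mathcal A_X$ lie in $\mathcal A_Y$. They span $TY$ because $\pi$ is a submersion. ∎

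**Lemma 11.** *On a Fano manifold $Z$ of Picard number one, the only integrable holomorphic subbundles of $TZ$ are $0$ and $TZ$.*

*Proof.* Suppose $\mathcal N$ is integrable of corank $r$, with $0<r<\dim Z$. Bott's vanishing theorem [Bo] gives $c_1(TZ/\mathcal N)^{r+1}=0$. Since $b_2(Z)=1$, it follows that $c_1(TZ/\mathcal N)=0$. But this quotient has positive degree on a very free curve. ∎

**Lemma 12 (continuation).** *Let $e:W\to Z$ be a holomorphic submersion with $W$ connected, and let $\kappa:e^*TZ\to\mathcal Q$ be a map of holomorphic vector bundles. Assume that*
$$\bigcap_{x\in O}\ker\kappa_x=0\quad\text{for every nonempty open subset }O\text{ of a fibre of }e.\tag{11}$$
*Suppose $\sigma\in H^0(W,\mathcal Q)$ equals $\kappa(e^*v)$ near some point, where $v$ is a local holomorphic vector field on $Z$. Then $e^*v$ extends to a section of $e^*TZ$ on $W$ that is locally pulled back from $Z$.*

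*Proof.* Near any point of $W$, take a product of balls $O_1\times O_2$ on which $e$ is the first projection. By (11), after shrinking $O_1$ there are $y_1,\dots,y_r\in O_2$ such that the map $(\kappa_{(z,y_i)})_i$ is injective for all $z\in O_1$ and has a holomorphic left inverse. Apply this inverse to $(\sigma(z,y_i))_i$ to obtain a vector field $v_1$ on $O_1$.

Suppose $\sigma=\kappa(e^*v')$ on a nonempty open set $O_1'\times O_2'$ in this chart. By the identity theorem, the equality holds on $O_1'\times O_2$. Hence $v'=v_1$ on $O_1'$, and $\sigma=\kappa(e^*v_1)$ on the whole chart.

So the set of points near which $\sigma$ has this form is open and closed. The local fields are unique by (11), so their pullbacks glue. ∎

### 6.2. Picard number one

**Proposition 13.** *Let $Z$ satisfy $(*)$, with Picard number one and dimension $k$, and suppose $Z\not\cong\mathbb P^k$. There is a subvariety $\mathcal C\subset TZ$ with the following property. The sheaf $\mathfrak a$ of holomorphic vector fields whose flows preserve $\mathcal C$ contains $\mathcal A_Z$, and its stalk at a general point is finite-dimensional.*

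*Proof.* By (F4), some component of $\operatorname{Hom}(\mathbb P^1,Z)$ consists of nonconstant maps of anticanonical degree at most $k$. For these maps $f^*TZ$ is not ample. Let $\mathcal H$ be the dense Zariski open subset of this component on which $h^0(f^*T^*Z)$ takes its minimum value $q>0$.

The set $\mathcal H$ is invariant under reparametrization. The pairs $(f,p)$ with $f\in\mathcal H$ form a vector bundle $\mathcal E\to\mathcal H$, so they are unobstructed. Write $f^*TZ=T_f^+\oplus\mathcal O^q$. The ample part $T_f^+$ is the common kernel of the sections $p$.

Define $\theta:\mathcal H\to TZ$ by $\theta(f)=\dot f(0)$. Let $\mathcal C$ be the closure of its image, an irreducible variety.

*Step 1: description of $\mathfrak a$.* Identify the tangent space of $TZ$ at $\dot f(0)$ with the space of 1-jets at $0$ of sections of $f^*TZ$. Then $d\theta(s)=j_0^1s$. Global sections of $T_f^+$ generate its 1-jets, so
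$$\operatorname{im}d\theta_f=\{j_0^1s:\ \partial_\zeta|_0\,p(s)=0\text{ for all }p\in\mathcal E_f\}.$$
In particular, $\dim\mathcal C=2k-q$.

The natural lift of a vector field $v$ to $TZ$ has value $j_0^1(v\circ f)$ at $\dot f(0)$. For general $f$, the image of $d\theta_f$ is the tangent space of $\mathcal C$. Hence $v\in\mathfrak a$ if and only if $p(v\circ f)$ is locally constant for all $(f,p)\in\mathcal E$. In particular, $\mathcal A_Z\subset\mathfrak a$.

It follows that $\mathcal C\to Z$ is locally trivial. The irreducible components of its fibres form a finite unramified cover of $Z$, which is connected because $\mathcal C$ is irreducible. Since $Z$ is simply connected, every fibre $\mathcal C_z$ is irreducible, of dimension $k-q$. Local triviality and the identity theorem also show that membership in $\mathfrak a$ persists under analytic continuation.

*Step 2: nondegeneracy.* Put $\mathcal N_z=\{\xi:\mathcal C_z+\mathbb C\xi=\mathcal C_z\}$. These spaces form a holomorphic subbundle $\mathcal N\subset TZ$.

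On $\mathcal H_z=\{f\in\mathcal H:f(0)=z\}$, the differential of $\theta$ has image $T_f^+(0)$, of dimension $k-q$. So every nonempty open $O\subset\mathcal H_z$ has Zariski dense image in $\mathcal C_z$. For general $f\in O$, the tangent space of $\mathcal C_z$ at $\dot f(0)$ is $T_f^+(0)$. A constant vector field is tangent to $\mathcal C_z$ exactly when it belongs to $\mathcal N_z$. Therefore
$$\bigcap_{f\in O}T_f^+(0)=\mathcal N_z.\tag{12}$$

In particular, local sections of $\mathcal N$ are annihilated by all the sections $p$. By Step 1 they belong to $\mathfrak a$, so their flows preserve $\mathcal N$. Thus $\mathcal N$ is integrable. It is a proper subbundle because $q>0$. Lemma 11 gives $\mathcal N=0$.

*Step 3: continuation along a curve.* Let $f\in\mathcal H$ and $v\in\mathfrak a_{f(0)}$. Take a small ball $\mathbb B\subset\mathcal H$ about $f$. Let $e:W=\mathbb B\times\mathbb P^1\to Z$ be evaluation, let $\mathcal Q$ be the pullback of $\mathcal E^*$, and let $\kappa$ be the natural pairing. Define
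$$\sigma(f_1,\zeta)(p)=p(0)\big(v(f_1(0))\big).$$
By Step 1, $\sigma=\kappa(e^*v)$ near $(f,0)$. Condition (11) follows from (12) and reparametrization. By Lemma 12, $v$ continues analytically along $f$ and all nearby curves, and the continued germs lie in $\mathfrak a$.

The $a$-jets of the continued germs form a section of $f^*J^a(TZ)$. This bundle has a filtration with quotients $\operatorname{Sym}^i(f^*T^*Z)\otimes f^*TZ$. Since $f$ is free of degree at most $k$, all line summands of these quotients have degree at most $k$. So a section that vanishes at $0$ to order $k+1$ is zero.

Consequently, if $v$ vanishes to order at least $a+k+1$ at $f(0)$, its continuation vanishes to order at least $a+1$ at $f(\infty)$. In other words, the vanishing order drops by at most $k$.

*Step 4: chains.* Fix $z$ with $\mathcal H_z\ne\emptyset$, which holds for general $z$. Consider chains $(f_1,\dots,f_m)$ in $\mathcal H$ with $f_1(0)=z$ and $f_{i+1}(0)=f_i(\infty)$. The spaces of such chains are smooth. Among their irreducible components, for all $m\ge1$, choose $\Gamma$ so that the closure $Z'$ of its set of endpoints $f_m(\infty)$ has maximal dimension.

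Append one more curve. Every component of the resulting space dominates $\Gamma$. By reparametrization, its endpoint closure contains the appended curves, and hence contains $Z'$. By maximality it equals $Z'$. Thus $\mathcal C_y\subset T_yZ'$ for general $y\in Z'$.

The linear spans of the $\mathcal C_y$ generate, under Lie brackets, a nonzero integrable distribution. It is a subbundle by transitivity, so it equals $TZ$ by Lemma 11. It is also tangent to $Z'$. Hence $Z'=Z$.

Choose a chain in $\Gamma$ at which the endpoint map is a submersion. Suppose $v\in\mathfrak a_z$ vanishes to order greater than $mk$. By Step 3, its continuation along this chain vanishes at the endpoints of all nearby chains. These endpoints fill an open set, so $v=0$. Thus $\mathfrak a_z$ embeds in a finite-dimensional jet space. ∎

### 6.3. Contractions onto projective space

**Proposition 14.** *Let $X$ satisfy $(*)$, and let $\phi:X\to Z=\mathbb P^k$ be the contraction of a facet of its cone of curves. Let $\pi:X\to Y$ contract an extremal ray outside that facet. Then one of the following holds.*

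1. *$X\cong\mathbb P^k\times Y$.*
2. *At each $x\in X$, the germs of vector fields that project under both $\phi$ and $\pi$ have a finite-dimensional space of $\phi$-projections.*

*Proof.* The map $(\phi,\pi)$ is finite, so $V_\phi\cap V_\pi=0$ generically. By transitivity, this holds everywhere. Thus $\phi$ restricts to an immersion on each fibre $F$ of $\pi$, and $\dim F>0$. If $\dim F=k$, each map $F\to\mathbb P^k$ is étale and hence an isomorphism. This gives the first alternative.

Suppose $\dim F<k$, and put
$$\mathcal N_z=\bigcap_{x\in\phi^{-1}(z)}d\phi(V_{\pi,x}).$$
The fibres of $\phi$ are connected. By the identity theorem, the intersection over any nonempty open subset of a fibre is therefore the same. So the projected flows of $\mathcal A_X$ preserve $\mathcal N$, and $\mathcal N$ is a subbundle.

Local sections of $\mathcal N$ lift uniquely to sections of $V_\pi$. Taking brackets of the lifts shows that $\mathcal N$ is integrable. By Lemma 11, $\mathcal N=0$.

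Let $v$ be a germ at $x$ with projections $v_Z$ and $v_Y$. Choose a ball $\mathbb B$ about $\pi(x)$ on which $v_Y$ is defined. Apply Lemma 12 with
$$W=\pi^{-1}(\mathbb B),\qquad e=\phi,\qquad\mathcal Q=\phi^*TZ/d\phi(V_\pi),$$
and with $\kappa$ the quotient map. For $\sigma$, take the image of $\pi^*v_Y$ under the map $\pi^*TY=TX/V_\pi\to\mathcal Q$. We conclude that $v_Z$ continues along the whole immersed fibre $F$ through $x$.

The normal bundle of this immersion is $\mathcal Q|_F$. Filter the continued fields by their order of vanishing $m$ along $F$. Taking leading terms embeds the $m$-th graded piece in
$$H^0(F,\operatorname{Sym}^m\mathcal Q^*\otimes\phi^*TZ).$$
By the Euler sequence, $\operatorname{Sym}^m\mathcal Q^*$ embeds in a direct sum of copies of $\phi^*\mathcal O(-m)$. Since $\phi^*\mathcal O(1)$ is ample on $F$, these finite-dimensional spaces vanish for large $m$. A field that vanishes to infinite order is zero, so the second alternative holds. ∎

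### 6.4. Conclusion

**Proof of Theorem 9.** We argue by induction on the dimension. Let $\phi_j:X\to Z_j$ be the contractions of the facets of the cone of curves. Each $Z_j$ has Picard number one and satisfies $(*)$, by Lemma 10. If the first alternative of Proposition 14 occurs for some $j$, we conclude by applying the induction hypothesis to $Y$. Assume it never occurs.

Let $\mathcal S$ be the sheaf of local holomorphic vector fields on $X$ satisfying two conditions:

- they project under every contraction of $X$;
- whenever $Z_j$ is not a projective space, the flow of the projection to $Z_j$ preserves the variety $\mathcal C$ of Proposition 13.

By Lemma 10 and Proposition 13, $\mathcal A_X\subset\mathcal S$.

The map $(\phi_j)_j:X\to\prod_jZ_j$ is finite, so a germ of $\mathcal S$ is determined by its projections. By Propositions 13 and 14, the stalk of $\mathcal S$ at a general point is finite-dimensional. The flows of $\mathcal A_X$ preserve the structures that define $\mathcal S$, and they act transitively. Hence all stalks of $\mathcal S$ have the same finite dimension.

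Represent a basis of one stalk on a connected neighbourhood. By the identity theorem it remains linearly independent in every stalk there, so it is a basis of each. Thus $\mathcal S$ is locally constant. Since $X$ is simply connected, every germ of $\mathcal S$ extends to a global vector field. The germs of $\mathcal A_X$ span $TX$, so $TX$ is globally generated. ∎

**Proof of Theorem B.** Let $X$ be Fano with $\mathrm{OB}\ge0$. By Proposition 8 and Theorem 9, $X$ is homogeneous. By the Borel–Remmert theorem, a homogeneous projective manifold is the product of an abelian variety and some $G/P$. Since $X$ is simply connected, $X=G/P$.

Conversely, the tangent bundle of $G/P$ is a quotient of a trivial bundle. The quotient of a constant metric is Griffiths semipositive, so it has $\mathrm{OB}\ge0$. ∎

**Proof of Corollary C.** By Lemma 6 and (9), $\mathcal P_1\rho$ is a positive curvature form for $-K_X$. Hence $X$ is Fano, and Theorem B applies. ∎
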